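# Rapidly decaying self-similar solutions of Smoluchowski's coagulation equation for homogeneity γ ≥ 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct positive, rapidly decaying self-similar solutions of Smoluchowski's coagulation equation for large classes of kernels of homogeneity γ ≥ 1. No closeness to a solvable kernel is assumed.

For γ = 1 we obtain the conjectured finite-mass profiles, for example for the shear kernel, and travelling waves for diagonally dominant kernels. For γ > 1 we obtain self-similar blow-up. For kernels of linear growth, and for an open set of product kernels, the profile also has the power law at the origin that describes gelation. For an explicit family of kernels we prove that the exponent is not the classical value (γ+3)/2.

## 1. Introduction

In conservative form, Smoluchowski's equation is
$$\partial_t(xf)+\partial_xJ_f=0,\qquad J_f(z)=\int_0^z\!\int_{z-x}^\infty xK(x,y)f(x)f(y)\,dy\,dx .$$
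Let $K$ be symmetric and homogeneous of degree $\gamma$. The function $f=s^{-\tau}\phi(x/s)$, with $\dot s=s^{2+\gamma-\tau}$, is a solution if
$$z^2\phi(z)=J_\phi(z)+(\tau-2)G(z),\qquad G(z)=\int_z^\infty x\phi(x)\,dx. \tag{P}$$
If $\gamma=1$ and $\tau=2$, then $x^2f$ is a travelling wave in $\log x$. If $\tau<1+\gamma$, then $s(t)$ blows up at a finite time $T$.

A *gelation profile* is a positive continuous solution of (P) with $2<\tau<1+\gamma$ that decays faster than every power at infinity and satisfies $\phi(x)\sim Ax^{-\tau}$ as $x\to0$, with $A>0$. For such a profile, $f(t,x)\to Ax^{-\tau}$ as $t\uparrow T$.

### Previous results

For $\gamma<1$, rapidly decaying profiles were constructed by Fournier and Laurençot [9] and by Escobedo, Mischler and Rodriguez Ricard [6]. The solvable kernels $x+y$ and $xy$ are understood by work of Menon and Pego [14]. For other kernels with $\gamma\ge1$, the best results I know are the following.

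* **γ = 1 and K(1,0) > 0.** Herrmann, Niethammer and Velázquez [12] conjectured a family of fat-tailed profiles ending in a rapidly decaying one. Bonacini, Niethammer and Velázquez [1] constructed the profiles with sufficiently fat tails. They left the rapidly decaying one open [1, Remark 1.4].
* **γ = 1 and K(1,0) = 0.** Travelling waves were studied by formal asymptotics and numerics [12, 15].
* **γ > 1.** Breschi and Fontelos [3] treated small perturbations of $xy$. As noted in [2], positivity of their profiles was not proved. The paper [2] treats the singular diagonal kernel for large $\gamma$.
* **The exponent.** Classical scaling theory predicts $\tau=(\gamma+3)/2$ [4, 11]. Numerical and formal work contradicts this [5, 13].

### New results

Let $\gamma\ge1$ and write
$$K(x,y)=x\,y^{\gamma-1}k(y/x)\quad(0<y\le x),\qquad k\in C([0,1]),\qquad \kappa=k(0).$$
We assume one of the following.

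* **(L)** Linear growth: $k>0$ on $[0,1)$.
* **(S)** Sublinear growth: $0<k(u)\le Cu^\delta$ on $(0,1]$, for some $\delta\in(0,1)$.

For exponential decay we use the condition
$$k(u)\ge\kappa-o(\sqrt u)\quad\text{as }u\to0. \tag{E}$$
It is automatic under (S). When $k$ approaches $\kappa$ slowly from below, formal calculations suggest stretched exponential tails [1, §2]. Write $M_p=\int x^p\phi$.

**Theorem 1.** *Assume (L) or (S). Then (P) has a positive continuous solution $\phi$ that decays faster than every power at infinity. Here $\tau=2$ if $\gamma=1$, and $2\le\tau<1+\gamma$ if $\gamma>1$. Under (E), $\phi(x)\le Ce^{-cx}$ for $x\ge1$. Moreover:*

* *(a) If $\gamma=1$ and (L) holds, then $\kappa M_1\le1$ and $\phi(x)=x^{-2+\kappa M_1+o(1)}$ as $x\to0$.*
* *(b) If $\gamma=1$ and (S) holds, then $c\le x^2\phi(x)\le C$ on $(0,1]$.*
* *(c) If $\gamma>1$ and (L) holds, then $\phi$ is a gelation profile.*
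* *(d) If $\gamma>1$ and (S) holds, then $\phi\le Cx^{-1-\gamma}$. If also $M_\gamma<\infty$, then $\phi$ is a gelation profile.*

Part (a) applies, with exponential decay, to the shear kernel $(x^{1/3}+y^{1/3})^3$, to $(x^{1/3}+y^{1/3})^2|x^{1/3}-y^{1/3}|$, and to $|x-y|$. Part (b) covers all the kernels $(xy)^\alpha(x+y)^{1-2\alpha}$, $\alpha>0$, of [12].

Next consider the standard gelling family
$$K_{\alpha,\beta}=x^\alpha y^\beta+x^\beta y^\alpha,\qquad(\alpha,\beta)\in\Omega=\{\alpha\le\beta\le1,\ \alpha+\beta>1\}.$$

**Theorem 2.** *For all $(\alpha,\beta)$ in a relatively open subset of $\Omega$ containing the whole edge $\beta=1$, the kernel $K_{\alpha,\beta}$ has an exponentially decaying gelation profile. In particular, $(xy)^a$ has one for all $a<1$ close to $1$.*

**Theorem 3.** *Let $K=xy^\alpha+x^\alpha y$ with $0<\alpha\le\frac12$. Every gelation profile satisfies*
$$\tau<2+\frac{\alpha}{3-2\alpha}\le\frac{\gamma+3}{2}.$$

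**What is not proved.** Part (d) is weaker than the other parts. Outside Theorem 2, I do not prove that $M_\gamma<\infty$ in that case. I also make no claim about uniqueness, stability, or the full fat-tailed family conjectured in [12].

### Method

Ferreira, Franco and Velázquez [7] solve (P) for $\gamma<1$ and the known exponent $\tau=(\gamma+3)/2$, which describes coagulation with injection. They take limits of steady states of truncated problems in self-similar variables. Their uniform bound comes from the flux identity (see also [8]): the flux through size $z$ dominates the *square* of the number of particles near $z$, yet equals an expression *linear* in $\phi$.

We use this idea with $\tau$ unknown. We choose a truncation that treats one high moment $M_q$ exactly, and let $\tau$ be the multiplier for the constraint $M_q=1$. Comparing two moment identities then rules out escape to infinity. Concentration at the origin only renormalizes $\tau$.

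Section 2 shows that weak solutions with all high moments have the stated properties. Sections 3 and 4 construct them. Section 5 proves Theorems 2 and 3.

## 2. Weak profiles

Put $\rho=\tau-1$. For a nonnegative Radon measure $\phi$ on $(0,\infty)$, set $N(z)=\phi([z,\infty))$ and $\mu=x^\gamma\phi$. Define
$$\Delta\psi=\psi(x+y)-\psi(x)-\psi(y),\qquad Q(\psi)=\tfrac12\iint K\,\Delta\psi\;\phi(dx)\phi(dy).$$
By symmetry we work on $\{y\le x\}$, giving the diagonal weight $\frac12$. Write $Q_p=Q(x^p)$, so that $Q_1=0$. For $p>1$,
$$Q_p=\int x^pv_p\,\phi,\qquad v_p(x)=\int_{y\le x}a_p(y/x)\,\mu(dy),\qquad a_p(u)=k(u)\frac{(1+u)^p-1-u^p}{u}.$$
The function $a_p$ is continuous on $[0,1]$ and comparable to $k$, and $a_p(0)=p\kappa$.

If $\theta\ge0$ and $\psi(x)=x\int_0^x\theta$, Tonelli's theorem gives
$$\int\theta J_\phi\,dz=Q(\psi),\qquad\int\theta G\,dz=\int\psi\,\phi. \tag{2.1}$$

**Definition.** A *weak profile* is a pair $(\phi,\rho)$ with $\phi\neq0$ and $\rho\ge1$ such that $M_{\gamma+1}<\infty$, $N(z)\le Cz^{-\gamma}$, and
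$$\int(x\psi'-\rho\psi)\,\phi=Q(\psi)\qquad\text{for all }\psi\in C_c^1(0,\infty). \tag{W}$$
In case (L) we also require $M_\gamma<\infty$. The profile *has all high moments* if $M_p<\infty$ for every $p\ge\gamma+1$.

Set $\ell=\kappa M_\gamma$ in case (L) and $\ell=0$ in case (S). For every $g\in C([0,1])$,
$$\int_{y\le x}(gk)(y/x)\,\mu(dy)\ \text{ is bounded and tends to }g(0)\ell\text{ as }x\to\infty. \tag{2.2}$$
Under (L) this is dominated convergence. Under (S) we have $\mu([z,2z])\le C$, so the integral is $O(\min(1,x^{-\delta}))$.

Throughout this section, $(\phi,\rho)$ is a weak profile.

**Lemma 4.**

1. *Let $p\ge1$, $a\ge0$ and $\int_{x\ge a/2}x^p\phi<\infty$. Then (W) holds for every $\psi\in C^1(0,\infty)$ that vanishes on $(0,a)$ and satisfies $|\psi|+x|\psi'|\le Cx^p$. In particular,*
$$(p-\rho)M_p=Q_p\quad\text{whenever }p\ge1\text{ and }M_p<\infty. \tag{2.3}$$
2. *The measure $\phi$ has a density, which satisfies (P) almost everywhere.*
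3. *The support of $\phi$ accumulates at $0$ and at $\infty$. Hence $J_\phi(z)>0$ for all $z>0$.*
4. *If $\gamma=1$ then $\rho=1$. If $\gamma>1$ then $\rho<\gamma$.*

*Proof.* (1) For $y\le x$ we have $|\Delta\psi|\le Cx^{p-1}y\mathbf 1_{x\ge a/2}$. Thus
$$|K\Delta\psi|\le Cx^p\mathbf 1_{x\ge a/2}\,k(y/x)\,y^\gamma, \tag{2.4}$$
which is integrable by (2.2). Standard cutoffs of $\psi$ obey the same bounds, so dominated convergence applies.

(2) Use (1) and (2.1) with $0\le\theta\in C_c(0,\infty)$.

(3) Suppose $b=\sup\operatorname{supp}\phi<\infty$. Take $\psi\ge0$ supported in $(b,\infty)$ with $\psi(2b)>0$. The left side of (W) vanishes. The right side is positive, because $\phi$ has a density and $K>0$ off the diagonal. This is a contradiction.

Suppose $a=\inf\operatorname{supp}\phi>0$. Then (P) on $(0,a)$ forces $\rho=1$. On $(a,2a)$ it then gives $\phi(z)\le C\int_a^z\phi$. By Gronwall's lemma $\phi=0$ there, a contradiction.

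(4) Under (L), use (2.3) with $p=\gamma$.

Under (S), (2.3) holds for $p=\gamma+s$ with $0<s\le1$, and gives $\rho\le\gamma$. Suppose $\rho=\gamma>1$, and put $e_j=\mu([2^{-j},2^{1-j}))$. Then $Q_p\ge c\sum_{j\ge1}2^{-js}e_j^2$, uniformly in $s$. By Cauchy–Schwarz,
$$Q_p=sM_p\le Cs+Cs\sum_{j\ge1}2^{-js}e_j\le Cs+C(sQ_p)^{1/2}.$$
So $Q_p=O(s)$. Letting $s\to0$ gives $e_j=0$ for all $j\ge1$, contradicting (3). ∎

**Lemma 5 (large sizes).**

1. *We have $\ell\le1$. If $\ell=1$, then $\phi$ has all high moments.*
2. *Condition (E) implies $\ell<1$.*
3. *If $\ell<1$ and $\phi$ has all high moments, then $\int_1^\infty e^{cx}\phi<\infty$ for some $c>0$.*

*Proof.* (1) Let $P(z)=\int(x-z)_+\phi>0$, so that $G=P-zP'$. Integrate (P) against $\theta(t)=zt^{-2}\mathbf 1_{t>z}$, which corresponds in (2.1) to $\psi=(x-z)_+$. We have $\Delta\psi\ge0$, and $\Delta\psi=y$ when $y\le z<x$. Therefore, as $z\to\infty$,
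$$-zP'\ge Q(\psi)\ge(\ell-o(1))(P-zP').$$
Hence $\ell\le1$. If $\ell=1$, then $-zP'/P\to\infty$, so $P$ decays faster than every power.

(2) Suppose $\ell=1$, so that (L) holds. Fix $\eta>0$, and choose $u_0>0$ such that $k(u)\ge\max(\kappa/2,\kappa-\eta\sqrt u)$ on $[0,u_0]$. On this interval, for integers $p\ge3$,
$$a_p(u)\ge p\kappa-p\eta\sqrt u+\frac{\kappa p^2u}{6}\ge p\kappa-\frac{3\eta^2}{\kappa}+\frac{\kappa p^2u}{12}.$$
Since $\kappa M_\gamma=1$,
$$v_p(x)\ge p-\frac{3\eta^2}{\kappa^2}-p\kappa\,\mu((u_0x,\infty))+\frac{\kappa p^2}{12x}\int_0^{u_0x}y\,\mu(dy).$$
By (1), $\mu((u_0x,\infty))=O(x^{-2})$. So the last two terms have nonnegative sum for $x\ge L$, with $L$ independent of $p$. As the support is unbounded, $\int_0^Lx^p\phi\le C2^{-p}M_p$. For large $p$, (2.3) now gives
$$p-\rho\ge(p-3\eta^2/\kappa^2)(1-C2^{-p}).$$
Letting $p\to\infty$ and then $\eta\to0$ gives $\rho\le0$, a contradiction.

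(3) We use truncated exponential weights, in the spirit of [10]. Fix $p\ge\gamma+1$ with $3\eta:=1-\rho/p-\ell>0$. For $s\in[0,1]$ and $n\in\mathbb N$, put $\omega=(1+sx/n)^n$ and $\psi=x^p\omega$.

The ratio $\psi'/\psi$ is decreasing and at least $p/x$, and $\omega(x+y)\le\omega(x)\omega(y)$. Hence
$$\Delta\psi\le y\,\frac{\psi'(x)}{\psi(x)}\,\psi(x+y)\le y\,\psi'(x)(1+y/x)^p\,\omega(y).$$
Define
$$W(x)=\int_{y\le x}(1+y/x)^pk(y/x)\,\mu(dy),\qquad Y(s)=2^p\|k\|_\infty\int(\omega-1)\,d\mu .$$
Then (W) gives
$$\int x\psi'\,\bigl(1-\rho/p-W-Y(s)\bigr)\,\phi\le0 .$$
By (2.2), $W$ is bounded and $W\le\ell+\eta$ on some $[L,\infty)$ with $L\ge1$. Thus $Y(s)\le\eta$ implies
$$\eta\int_L^\infty x\psi'\phi\le C\int_0^Lx\psi'\phi\le C',$$
uniformly in $n$ and $s$. Since $\omega-1\le sx\omega$, this in turn implies $Y(s)\le C_1s$.

The function $Y$ is continuous and $Y(0)=0$. So these bounds hold for all $s\le\min(1,\eta/(2C_1))$. Now let $n\to\infty$. ∎

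**Lemma 6 (small sizes).**

1. *Let $\gamma>1$ and $M_\gamma<\infty$. Then $M_p<\infty$ for $\rho<p\le\gamma$. Moreover $\rho>1$, and $(\rho-1)z^{\rho-1}G(z)\to Q_\rho\in(0,\infty)$ as $z\to0$.*
2. *Let $\gamma=1$ and assume (L). Then $M_{1-\sigma}<\infty$ for some $\sigma\in(0,1)$.*

*Proof.* (1) Take $\psi=x^\gamma(x+\eta)^{p-\gamma}$. Since $p\psi\le x\psi'\le\gamma\psi$, we have $\Delta\psi\le C(y/x)\psi(x)$ for $y\le x$, uniformly in $\eta$. So
$$(p-\rho)\int\psi\,\phi\le C\int\psi(x)\,\mu((0,x])\,\phi(dx).$$
The contribution of small $x$ can be absorbed on the left. Letting $\eta\to0$ gives $M_p<\infty$.

Suppose $\rho=1$. Integrate (P) against $t^{\gamma-2}\mathbf 1_{t\le z}$. For $x\le z$, treating $y\le x$ and $y>x$ separately gives
$$xK(x,y)\int_x^{\min(x+y,z)}t^{\gamma-2}dt\le Cx^\gamma y\min(y,z)^{\gamma-1}.$$
Therefore
$$\mu((0,z])\le C\mu((0,z])\int\min(1,z/y)^{\gamma-1}\mu(dy).$$
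The last integral tends to $0$ with $z$. This contradicts Lemma 4(3), so $\rho>1$.

Finally, (P) says that $-(z^{\rho-1}G)'=z^{\rho-2}J_\phi$. Integrating over $(0,\infty)$ and using (2.1) gives the stated limit. It is finite because $Q_\rho\le CM_{(\rho+\gamma)/2}^2$.

(2) Let $H(z)=\mu((0,z])$. Keeping only $y\ge1$ in $J_\phi$ gives $zH'\ge cH$ for almost every $z\le\frac12$. So $H\le Cz^c$ there. ∎

**Proposition 7.** *A weak profile with all high moments has all the properties listed in Theorem 1.*

*Proof.* **Pointwise bounds.** Put $U=z^2\phi$ and $\Lambda(x,r)=\int_r^\infty K(x,y)\phi(dy)$. Splitting $J_\phi$ at $x=z/2$ turns (P) into $U=E+\mathcal NU$, where
$$\mathcal NU(z)=\int_{z/2}^zU(x)\Lambda(x,z-x)\frac{dx}{x},$$
$$0\le E(z)-(\rho-1)G(z)\le\int_0^{z/2}\!\!\int_{z/2}^\infty k(x/y)\,y\,\phi(dy)\mu(dx)\le CG(z/2). \tag{2.5}$$
For $0<r\le x$ and $\sigma\in(0,1)$ we have $\Lambda(x,r)\le(x/r)^{1-\sigma}B(x)$, where
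$$B(x)=\int_{y\le x}k(y/x)(x/y)^\sigma\mu(dy)+\int_{y>x}k(x/y)(x/y)^{\gamma-1}\mu(dy).$$
We bound $B$ as follows.

* Under (S), take $\sigma=\delta/2$. Then $B\le Cb\le C$, where $b(x)=\int\min(x/y,y/x)^{\delta/2}\mu(dy)$.
* If $\gamma>1$ and $M_\gamma<\infty$, take $\sigma<\gamma-\rho$. Lemma 6(1) gives $B\le Cx^\sigma$.
* If $\gamma=1$ and (L) holds, take $\sigma$ from Lemma 6(2). The first integral in $B$ is $O(x^\sigma)$ and the second is bounded.

In all cases, the kernel of $\mathcal N$ is at most $C(1+z)z^{-\sigma}(z-x)^{\sigma-1}$. Fix an integer $n\ge1/\sigma$. By the Beta integral, the kernel of $\mathcal N^n$ is at most $C(1+z)^n/z$, and it is supported in $[2^{-n}z,z]$. Iterating $U=E+\mathcal NU$ gives
$$U(z)\le C(1+z)^n\Bigl(\sup_{[2^{-n}z,z]}E+\int_{2^{-n}z}^zx\phi\Bigr)\le C(1+z)^nG(2^{-n-1}z). \tag{2.6}$$
Under (S), the factor $(1+z)^n$ can be omitted.

So $U$ is locally bounded. The part of $J_\phi(z)$ with $x>z-\eta$ is then $O(\eta^\sigma)$, locally uniformly in $z$. The remaining part is continuous by dominated convergence. Hence $\phi$ is continuous and (P) holds everywhere.

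Lemma 4 gives positivity and the range of $\tau$. Lemma 5 and (2.6) give the decay at infinity.

**Parts (c) and (d).** For $\gamma>1$ we have $G\le Cz^{1-\gamma}$, so $\phi\le Cz^{-1-\gamma}$. If $M_\gamma<\infty$, Lemma 6 and (2.6) give $U\le Cz^{1-\rho}$ on $(0,1]$. Then, as $z\to0$,
$$J_\phi(z)\le C\bigl(\mu((0,z])+z^\sigma\bigr)z^{1-\rho}=o(z^{1-\rho}).$$
By (P) and Lemma 6, $\phi(z)\sim Q_\rho z^{-\tau}$ and $\tau>2$.

**Part (a).** Let $H(z)=\mu((0,z])$. By (2.5), $E\le CH$, so (2.6) gives $U\le CH$ on $(0,1]$. The part of $J_\phi$ with $y<x$ is therefore $O(z^\sigma H)$. The part with $y\ge x$ equals
$$\int_0^z\!\int_{y\ge\max(x,z-x)}k(x/y)\,\mu(dy)\mu(dx)=(\ell+o(1))H(z).$$
Thus $U=zH'\sim\ell H$ as $z\to0$. Together with Lemma 5(1), this gives (a).

**Part (b).** Let $h(z)=z^{-\delta}\int_0^zx^\delta\mu(dx)$. Then $0<h\le C$ and $zh'=U-\delta h$. By (2.5), $E\le Cbh$. So (2.6) gives $U\le Ch$, which proves the upper bound. Inserting this into $U=E+\mathcal NU$ gives
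$$zh'\le(Cb-\delta)h .$$
In particular $h(Lz)\le L^Ch(z)$ for $L\ge1$. Hence
$$b(z)\le CL^{-\delta/2}+\mu([z/L,Lz])\le CL^{-\delta/2}+L^{C+2\delta}h(z).$$
Choosing $L$ large, we find $\eta\in(0,h(1))$ such that $h(z)\le\eta$ implies $h'(z)<0$. It follows that $h\ge\eta$ on $(0,1]$.

Also $h(z)\le CL^{-\delta}+\mu([z/L,z])$. So for large $L$ we have $\mu([z/L,z])\ge\eta/2$ for all $z\le1$. For $z\le1/L$ this yields
$$U(z)=J_\phi(z)\ge\Bigl(\min_{[L^{-2},1]}k\Bigr)\mu([z/L,z])\,\mu([z,Lz])\ge c .$$
On $[1/L,1]$, use continuity and positivity. ∎

## 3. The truncated problem

In this section we assume $k(1)>0$. Fix $q\ge\gamma+2$. Let $0<\varepsilon\le\frac13$, $R=1/\varepsilon$ and $I=[\varepsilon,R]$. For a function $\psi$ on $I$, let $\tilde\psi$ be its extension by $\tilde\psi(x)=\psi(R)(x/R)^q$ for $x>R$.

An *$\varepsilon$-profile* is a nonnegative measure $\phi$ on $I$ with $M_q=1$ such that, with $\rho:=q-Q_q$,
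$$\int\Bigl[x\psi'-\rho\psi+\frac\varepsilon x(q\psi-x\psi')\Bigr]\phi=Q(\tilde\psi)\qquad\text{for all }\psi\in C^1(I). \tag{3.1}$$

**Lemma 8.** *An $\varepsilon$-profile exists. This remains true if the kernel depends on $\phi$, continuously from the weak topology to $C(I^2)$.*

*Proof.* Let $m$ be a probability measure on $I$ and put $\phi=x^{-q}m$. For $\eta\in(0,1)$ and $t>0$, define $Tm$ by
$$\int\chi\,dTm=\int\chi\,dm+t\Bigl\{Q(\widetilde{x^q\chi})-Q_q\int\chi\,dm+\int\frac{\chi(x-\eta(x-\varepsilon))-\chi(x)}{\eta}\,dm\Bigr\}$$
for $\chi\in C(I)$. The expression in braces vanishes for $\chi=1$. Its negative terms are
$$-\int\chi(x)\Bigl[\int K(x,y)\phi(dy)+Q_q+\eta^{-1}\Bigr]m(dx),$$
and the bracket is bounded uniformly in $x$ and $m$.

So for small $t$, $T$ is a weakly continuous self-map of the compact convex set of probability measures on $I$. By the Schauder–Tychonoff theorem it has a fixed point. Any weak limit of such fixed points as $\eta\to0$ satisfies
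$$\int\bigl[(x-\varepsilon)\chi'+Q_q\chi\bigr]dm=Q(\widetilde{x^q\chi}),\qquad\chi\in C^1(I).$$
This is (3.1) with $\psi=x^q\chi$. ∎

**Lemma 9.** *Every $\varepsilon$-profile satisfies*
$$(p-\rho)M_p\le Q_p+2\varepsilon^{q-p}Q_q\qquad(1\le p<q), \tag{3.2}$$
$$(p-\rho)M_p\le Q_p+\varepsilon p(1+M_p)\qquad(p\ge q+1). \tag{3.3}$$
*For small $\varepsilon$ it also satisfies*
$$1-C\varepsilon\le\rho\le q,\qquad N(z)\le Cz^{-\gamma}\quad(z>0). \tag{3.4}$$
*The constants and the smallness of $\varepsilon$ depend only on $q$, an upper bound for $k$, and a positive lower bound for $k$ on $[\frac12,1]$.*

*Proof.* **Moments.** For $\psi=x^p$, the left side of (3.1) is $(p-\rho)M_p+\varepsilon(q-p)M_{p-1}$. If $p\ge q+1$, then $\tilde\psi\le\psi$ and $M_{p-1}\le1+M_p$. This gives (3.3).

If $p<q$ and $y\le x\le R<x+y$, then
$$(\tilde\psi-\psi)(x+y)\le R^{p-q}\bigl((x+y)^q-x^q\bigr)\le2R^{p-q}\Delta(x^q).$$
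This gives (3.2).

**The exponent.** Clearly $\rho\le q$. Suppose $\rho<1$. Then $1\le Q_q\le CM_\gamma$, so Hölder's inequality and $M_q=1$ give $M_1\ge c$. By (3.2),
$$(1-\rho)M_1\le2\varepsilon^{q-1}(q-\rho).$$
For small $\varepsilon$ we conclude that $1-\rho\le C\varepsilon$ and $(1-\rho)_+M_1\le1$.

**The flux bound.** Let $\Psi(t)$ equal $0$ on $[0,1]$, $(t-1)^2/2$ on $[1,2]$, and $t-\frac32$ on $[2,\infty)$. For $z\in[\varepsilon,1]$, take $\psi=z\Psi(x/z)$.

Since $\psi/x^q$ decreases on $[3,\infty)$, we have $\tilde\psi\ge\psi$. By convexity, $\Delta\psi\ge0$ everywhere and $\Delta\psi\ge z/2$ for $x,y\ge z$. Also
$$0\le\psi\le x\mathbf 1_{x\ge z},\qquad x\psi'-\psi\le\tfrac32z\mathbf 1_{x\ge z}.$$
So (3.1) gives
$$c\,z^{1+\gamma}\phi([z,2z])^2\le(q+2)\,zN(z)+1 .$$
Let $S=\sup_z z^\gamma N(z)$, which is finite. Since $\gamma\ge1$, for $z\in[\varepsilon,1]$ we obtain
$$z^\gamma N(z)\le C\sqrt{S+1}+2^{-\gamma}S.$$
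For $z\ge1$ we have $z^\gamma N(z)\le M_q=1$. Values $z<\varepsilon$ do not affect $S$. Hence $S\le C$. ∎

We call a weak profile with all high moments and $M_q=1$ a *$0$-profile*. The dilation $\phi\mapsto r^{1+\gamma}\phi(r\,\cdot)$ preserves (W), $\rho$ and $M_\gamma$, so $M_q=1$ is only a normalization. By (2.3), a $0$-profile satisfies $\rho=q-Q_q$ and (3.3) with $\varepsilon=0$. It also satisfies (3.2) with $\varepsilon=0$ whenever $M_p<\infty$.

## 4. Removing the truncation

Narrow convergence means convergence against bounded continuous functions.

**Proposition 10.** *Let $\phi_n$ be $\varepsilon_n$-profiles, with $0\le\varepsilon_n\to0$, for kernels of degree $\gamma$ with $k_n\to k$ uniformly. Assume one of the following:*

* *$k$ satisfies (L), and $M_\gamma(\phi_n)$ is bounded;*
* *$k$ satisfies (S), $k_n=k$, and $\varepsilon_n>0$.*

*Then, along a subsequence, $\rho_n\to\rho\ge1$ and $\phi_n\to\phi$ vaguely on $(0,\infty)$. In case (L), $\mu_n\to\mu+d\delta_0$ narrowly on $[0,\infty)$ for some $d\ge0$. In case (S), put $d=0$.*

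*The number $w=1-\kappa d$ is positive, and $(\phi/w,\rho/w)$ is a weak profile with all high moments.*

*Proof.* The convergences follow from (3.4), the hypotheses, and $M_q(\phi_n)=1$. In both cases $\int_0^zx^q\phi_n\le Cz^{q-\gamma}$.

**The limit equation.** Let $\psi\in C_c^1(0,\infty)$. For large $n$ we have $\tilde\psi=\psi$.

In case (S), the measures $x^{\gamma+\delta/2}\phi_n$ are bounded and tight on $(0,\infty)$. The function $K\Delta\psi/(xy)^{\gamma+\delta/2}$ is continuous, and it is bounded by (2.4). So $Q(\psi)$ passes to the limit.

In case (L), the function $K\Delta\psi/(xy)^\gamma$ is bounded and vanishes near the origin. It extends continuously to $[0,\infty)^2$, with value $\kappa x^{1-\gamma}\psi'(x)$ at $(x,0)$. It is the uniform limit of the corresponding functions for $k_n$. So the collision terms converge to $Q(\psi)+\kappa d\int x\psi'\phi$.

In both cases,
$$\int(w\,x\psi'-\rho\psi)\,\phi=Q(\psi). \tag{4.1}$$

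**The limit is not zero.** Put $\lambda=\kappa(d+M_\gamma(\phi))$ in case (L), and $\lambda=0$ in case (S). For each $p>1$, the functions $v_{p,n}$ are uniformly bounded, and
$$v_{p,n}(x)\to p\lambda\quad\text{as }\min(x,n)\to\infty. \tag{4.2}$$
In case (L) this follows from the narrow convergence of $\mu_n$. In case (S) it follows from $v_{p,n}\le C\min(1,x^{-\delta})$.

Suppose first that $\lambda<1$. Take any $p\ge q+1$ with $p-\rho>p\lambda$, and suppose that $M_p(\phi_n)\to\infty$ along a subsequence. The probability measures $x^p\phi_n/M_p(\phi_n)$ then give vanishing mass to each interval $(0,L]$. So (3.3) and (4.2) give $p-\rho\le p\lambda$, a contradiction. Hence all high moments of $\phi_n$ are bounded, and $M_q(\phi)=1$.

Suppose next that $\lambda\ge1$. If $\phi=0$, the probability measures $x^q\phi_n$ give vanishing mass to each $(0,L]$. Then
$$q-\rho=\lim Q_q(\phi_n)=q\lambda\ge q,$$
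which contradicts $\rho\ge1$. So $\phi\ne0$ in this case too.

**Conclusion.** As in Lemma 4(1), equation (4.1) extends to $\psi=x^q$. This gives $wq\ge\rho$, so $0<w\le1$. Dividing (4.1) by $w^2$ shows that $(\phi/w,\rho/w)$ is a weak profile.

If $\lambda<1$, we have already bounded its high moments. If $\lambda\ge1$, it has $\ell=\kappa M_\gamma(\phi)/w\ge1$, and Lemma 5(1) applies. ∎

**Proof of Theorem 1.** By Proposition 7, it suffices to find a weak profile with all high moments.

If $k(1)>0$, apply Proposition 10 to the $\varepsilon$-profiles of Lemma 8. In case (L) we must bound $M_\gamma$. We have $a_q\ge c$ on $[0,1]$, and $x^qy^\gamma\ge x^\gamma y^q$ for $y\le x$. Hence
$$q-\rho=Q_q\ge cM_qM_\gamma=cM_\gamma,$$
and (3.4) gives the bound.

If $k(1)=0$, we are in case (L). By the previous case, each $k_n=k+1/n$ has a $0$-profile $\phi_n$. Lemma 5(1) gives $\kappa M_\gamma(\phi_n)\le1$, so Proposition 10 applies again. ∎

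## 5. The kernels $x^\alpha y^\beta+x^\beta y^\alpha$

Here $k(u)=u^{1-\alpha}+u^{1-\beta}$, and (E) holds. Condition (L) holds if $\beta=1$, and (S) holds if $\beta<1$.

Let $\beta=1$ and $\alpha<1$, so that $\gamma=1+\alpha$ and $\kappa=1$. Then $Q_2=2M_2M_\gamma$. For any weak profile, (2.3) with $p=2$ and $p=\gamma$ gives
$$2-\rho=2M_\gamma,\qquad\gamma-\rho=\frac{Q_\gamma}{M_\gamma}\ge\frac{2-\rho}{4}\,\min_{[0,1]}a_\gamma. \tag{5.1}$$
If $\alpha=\beta=1$, then $\kappa=2$, $Q_2=2M_2^2$ and $Q_3=6M_2M_3$. These identities give $\rho=\frac32$.

### Proof of Theorem 3

By (2.1), a gelation profile is a weak profile. For $0<u\le1$,
$$a_\gamma(u)=(1+u^{1-\alpha})(1-u^\alpha)+(1+u^{1-\alpha})\frac{(1+u)\bigl((1+u)^\alpha-1\bigr)}{u}.$$
The first term equals $1-u-u^\alpha+u^{1-\alpha}$. It is concave in $\alpha\in[0,\frac12]$, with endpoint values $0$ and $1-u$. So it is at least $2\alpha(1-u)$.

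Since $\log(1+u)>2u/(2+u)$, the second term exceeds
$$\frac{2\alpha(1+u)^2}{2+u}=2\alpha\Bigl(u+\frac1{2+u}\Bigr).$$
Adding the two bounds gives $a_\gamma(u)>8\alpha/3$. Also $a_\gamma(0)=1+\alpha>8\alpha/3$. By (5.1),
$$1+\alpha-\rho>\tfrac{2\alpha}{3}(2-\rho),\qquad\text{that is,}\qquad\rho<1+\frac{\alpha}{3-2\alpha}.$$
Finally $\alpha/(3-2\alpha)\le\alpha/2$ for $\alpha\le\frac12$, and $(\gamma+3)/2=2+\alpha/2$. ∎

### Proof of Theorem 2

Fix $q=4$, so that Lemma 9 holds uniformly on $\Omega$. Fix $\xi_0=(\alpha_0,1)\in\Omega$. Below, $\gamma$ and $\kappa$ refer to $K_{\xi_0}$.

By (5.1) and the remark after it, all weak profiles of $K_{\xi_0}$ satisfy $\rho\le\bar\rho$ for some $\bar\rho\in[1,\gamma)$. Fix $\bar\rho<p'<p<\gamma$.

**Claim.** *Let $\phi_n$ be $\varepsilon_n$-profiles for $K_{\xi_n}$, where $0\le\varepsilon_n\to0$ and $\xi_n\to\xi_0$. Assume either*

* *(A) $\xi_n=\xi_0$ for all $n$, or*
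* *(B) $\varepsilon_n>0$ and $M_p(\phi_n)$ is bounded.*

*Then, along a subsequence, $M_p(\phi_n)\to M_p(\phi)<\infty$ for some $0$-profile $\phi$ of $K_{\xi_0}$.*

Let $\gamma_n$ be the degree of $K_{\xi_n}$. We pass to subsequences freely, so that $\rho_n\to\rho$ and $\phi_n\to\phi$ vaguely.

*Step 1: the measures $\mu_n=x^{\gamma_n}\phi_n$ are bounded and tight on $(0,\infty)$.* In case (B) this follows from $p<\gamma<q$.

In case (A), $M_\gamma(\phi_n)$ is bounded as in the proof of Theorem 1. So Proposition 10 applies, and we must show that $d=0$. Put $M=M_\gamma(\phi)>0$ and $a^*=\max a_\gamma$. Equation (4.1) with $\psi=x^\gamma$ gives
$$(\gamma-\rho)M=Q_\gamma(\phi)+\gamma\kappa dM. \tag{5.2}$$
In particular $\gamma-\rho\ge\gamma\kappa d$.

The function $a_\gamma(\min(x,y)/\max(x,y))$, given the value $a^*$ at the origin, is upper semicontinuous on $[0,\infty)^2$. So (3.2) with exponent $\gamma$ gives
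$$(\gamma-\rho)(M+d)\le Q_\gamma(\phi)+\gamma\kappa dM+\tfrac12a^*d^2 .$$
Subtracting (5.2), we obtain
$$\gamma\kappa d^2\le(\gamma-\rho)d\le\tfrac12a^*d^2.$$

It remains to check that $a^*<2\gamma\kappa$. If $\gamma<2$, this follows from $\kappa=1$, $k\le2$, $a_\gamma(0)=\gamma$, and the inequality $(1+u)^\gamma-1-u^\gamma<\gamma u$ for $u>0$. If $\gamma=2$, then $a^*=4<8$. Hence $d=0$.

*Step 2: $\phi$ is a $0$-profile.* For $\psi\in C_c^1(0,\infty)$, the functions $K_{\xi_n}\Delta\psi/(xy)^{\gamma_n}$ are uniformly bounded and converge locally uniformly on $(0,\infty)^2$. By Step 1, $\phi$ solves (W) for $K_{\xi_0}$.

So $\phi$ is either zero or a weak profile. In both cases $\lambda:=\kappa M_\gamma(\phi)<1$, by Lemma 5(2).

Since $\limsup k_n(u)\le\kappa$ as $u\to0$ and $n\to\infty$, for every $r>1$ we have
$$\limsup_{\min(x,n)\to\infty}v_{r,n}(x)\le r\lambda.$$
The case $\lambda<1$ in the proof of Proposition 10 used only this upper bound and the boundedness of $v_{r,n}$. Hence all high moments of $\phi_n$ are bounded and $M_q(\phi)=1$. In particular $\rho\le\bar\rho$.

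*Step 3: convergence of $M_p$.* Each $M_{p'}(\phi_n)$ is finite; for $\varepsilon_n=0$ this is Lemma 6. By tightness, there is $z_0>0$ such that
$$v_{p',n}\le\tfrac12(p'-\bar\rho)\quad\text{on }(0,z_0]\text{ for all }n.$$
So (3.2) gives
$$\bigl(p'-\rho_n-\tfrac12(p'-\bar\rho)\bigr)M_{p'}(\phi_n)\le Cz_0^{p'-q}+C.$$
Thus $M_{p'}(\phi_n)$ is bounded. Since $p'<p<q$, the claim follows.

**End of the proof.** By the claim with $\varepsilon_n=0$, there is $L$ such that every $0$-profile of $K_{\xi_0}$ has $M_p\le L-1$.

Two further applications of the claim, by contradiction, give $\varepsilon_0>0$ and a convex neighbourhood $V$ of $\xi_0$ in $\Omega$ such that, for $0<\varepsilon<\varepsilon_0$:

* (i) every $\varepsilon$-profile of $K_{\xi_0}$ has $M_p<L$;
* (ii) no $\varepsilon$-profile of $K_\xi$ with $\xi\in V$ has $M_p\in[L,L+1]$.

Shrink $V$ so that $\alpha+\beta>p$ on it, and fix $\xi=(\alpha,\beta)\in V$. Apply Lemma 8 with the $\phi$-dependent parameter
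$$\xi(\phi)=\xi+\min\bigl(1,(M_p(\phi)-L)_+\bigr)(\xi_0-\xi).$$
This gives an $\varepsilon$-profile $\phi_\varepsilon$ for $K_{\xi(\phi_\varepsilon)}$.

If $M_p(\phi_\varepsilon)\ge L+1$, then $\xi(\phi_\varepsilon)=\xi_0$, contradicting (i). The range $[L,L+1]$ is excluded by (ii). Hence $M_p(\phi_\varepsilon)<L$ and $\xi(\phi_\varepsilon)=\xi$.

Let $\varepsilon\to0$. Proposition 10 gives a weak profile for $K_\xi$ with all high moments and $M_p<\infty$. In particular $M_{\alpha+\beta}<\infty$. By Proposition 7, it is an exponentially decaying gelation profile. ∎
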